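\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\def\PP{\mathbf{P}}
\def\OO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Rational points on strata of differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected component of every stratum of holomorphic abelian differentials contains infinitely many differentials defined over $\QQ$, with all zeros rational, on curves whose Jacobians have endomorphism ring $\ZZ$. Consequently, each component is the $\mathrm{GL}_2^+(\mathbb R)$-orbit closure of a differential defined over $\QQ$. The curves move in explicit linear systems on rational surfaces. We also produce rational points on all components of strata of holomorphic quadratic differentials of genus at least $5$.
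\end{abstract}

\maketitle

Strata of abelian differentials parametrize curves with a canonical divisor of prescribed shape. For $g\geq 2$ and a partition $\mu=(m_1,\ldots,m_n)$ of $2g-2$ into positive parts, the projectivized stratum
$$
\cP(\mu):=\Bigl\{[C,z_1,\ldots,z_n]\in \cM_{g,n}:\ \OO_C(m_1z_1+\cdots+m_nz_n)\cong\omega_C\Bigr\}
$$
has pure dimension $2g-2+n$. Up to relabelling zeros of equal order, its connected components are given by the following theorem of Kontsevich and Zorich \cite{KZ}. For $\mu=(2g-2)$ and $\mu=(g-1,g-1)$ there is a \emph{hyperelliptic} component, and in genus $2$ there is nothing else. For $g\geq 3$, the rest of the stratum is connected if some $m_i$ is odd. If all $m_i$ are even, it consists of an \emph{odd} and an \emph{even} component, according to the parity of $h^0\bigl(C,\sum \frac{m_i}{2}z_i\bigr)$, except that the even one is absent for $g=3$.

\vskip 4pt

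This paper answers the question whether all these components have points over $\QQ$. Their non-emptiness is usually proved by gluing polygons or by smoothing nodal curves, and neither method controls the field of definition. In small genus the strata can be reached through pencils on surfaces, as in the work of Barros \cite{Ba} and Bud \cite{Bud}. In large genus no parametrization is to be expected. For instance, Chen, Costantini and M\"oller \cite{CCM} showed that the odd component of $\cP(2g-2)$ is of general type for $g\geq 13$, so Lang's conjecture confines its rational points to a proper subvariety. The explicit examples in arbitrary genus of which we are aware are hyperelliptic curves and other special covers, such as those in \cite{Bul} and \cite{MW}. They concern particular partitions, and we know of no earlier result covering all components.

\vskip 4pt

We look for examples that owe nothing to automorphisms or to torsion relations. Call a smooth pointed curve $[C,z_1,\ldots,z_n]$ in characteristic zero \emph{Jacobian general} if the geometric endomorphism ring of $JC$ is $\ZZ$ and the classes $z_1-z_n,\ldots,z_{n-1}-z_n\in JC$ are linearly independent over $\ZZ$.

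\begin{thm}\label{main1}
Let $g\geq 2$, let $\mu$ be a partition of $2g-2$ and let $\cP$ be a connected component of $\cP(\mu)$. There are infinitely many curves $C$ over $\QQ$, pairwise non-isomorphic over $\CC$, with points $z_1,\ldots,z_n\in C(\QQ)$, such that $[C,z_1,\ldots,z_n]$ lies in $\cP$ and is Jacobian general. If $\cP$ is not a hyperelliptic component, these curves can be taken non-hyperelliptic.
\end{thm}

Theorem \ref{main1} has a consequence in Teichm\"uller dynamics. Almost every differential has dense $\mathrm{GL}_2^+(\mathbb R)$-orbit in its component, but this says nothing about a given countable set. Wright \cite{Wr} gave a criterion for density in terms of periods, and Mirzakhani and Wright \cite{MW} found unfoldings of triangles with dense orbit in infinitely many strata. Combining Theorem \ref{main1} with the results of \cite{EMM} and \cite{MW}, we obtain:

\begin{cor}\label{dense}
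Every connected component of a stratum of abelian differentials is the $\mathrm{GL}_2^+(\mathbb R)$-orbit closure of a pair $(C,\omega)$ defined over $\QQ$ whose zeros are all rational.
\end{cor}

The construction also shows that the subvariety predicted by Lang's conjecture must have more than half the dimension of the stratum.

\begin{thm}\label{main2}
For $g\geq 7$, every component of $\cP(\mu)$ contains a subvariety of dimension at least $g+n-1$ which is unirational over $\QQ$.
\end{thm}

The idea is to put all the zeros on one smooth rational curve $R$ in a rational surface $S$, where their positions and multiplicities can be chosen freely. For the components which are neither even nor hyperelliptic, we use trigonal curves $C$ with $K_S+C\equiv R$. These always give the odd parity. For the even components we use tetragonal curves on which $R$ cuts out a theta characteristic. On $\PP^1\times\PP^1$ this works only when $g\equiv 3 \bmod 6$, and we reach the other genera by imposing up to five tacnodes tangent to a ruling. In both cases the curves with prescribed trace on $R$ form a linear system, in which the curves containing $R$ form a hyperplane. Marking the base points of a linear system, and testing generality on a hyperplane of reducible members through a non-torsion condition, is a technique used for Brill--Noether questions by Farkas and Tarasca \cite{FT}, building on \cite{ABFS}. Here the non-torsion condition controls the extension class of a generalized Jacobian.

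\subsection{Quadratic differentials.}
A different and more elementary construction, based on the square root approximation of Mestre \cite{Me} and Shioda \cite{Sh}, applies to quadratic differentials. As usual, squares of abelian differentials are excluded from these strata.

\begin{thm}\label{main3}
For $g\geq 5$, every connected component of every projectivized stratum of holomorphic quadratic differentials contains infinitely many points represented by differentials over $\QQ$ with all zeros rational.
\end{thm}

In Theorem \ref{main3} we make no claim about Jacobians, and we do not treat $g\leq 4$. Some restriction on poles and on the order of the differentials is needed in statements of this kind. The genus one stratum of meromorphic differentials of type $(11,-11)$ is the modular curve $Y_1(11)$, which has no rational points, see \cite{Ma}. A $k$-differential with simple rational zeros gives $k(2g-2)$ rational points on a curve of genus $g$. For fixed $g$ and large $k$, this would contradict Lang's conjecture by \cite{CHM}.

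\section{Pencils on rational surfaces and trigonal differentials}\label{sect1}

Varieties are over $\CC$ unless stated otherwise, and $\equiv$ denotes linear equivalence. Relabelling zeros preserves all the properties we are after, so we may identify components which differ by a relabelling. We begin with the passage from complex to rational points.

\begin{lem}\label{special}
Let $T$ be a smooth $\QQ$-rational variety carrying a family of smooth $n$-pointed curves defined over $\QQ$, such that $T\to\cM_g$ is not constant. If one geometric fibre is Jacobian general, then so are the fibres over a Zariski dense subset of $T(\QQ)$. These include infinitely many curves that are pairwise non-isomorphic over $\CC$.
\end{lem}

\begin{proof}
Endomorphism rings inject under specialization, and relations among sections persist. Hence the generic fibre is Jacobian general. For an abelian scheme over $T$, the following two statements hold at all points of $T(\QQ)$ outside a thin set. The geometric endomorphism ring equals that of the generic fibre, by the theorem of Serre and Noot \cite[\S 1]{No}. Specialization is injective on a given finitely generated group of sections, by N\'eron's theorem \cite[\S 11.1]{Se}. By Hilbert's irreducibility theorem, the complement of a thin set is Zariski dense in $T$. Its image in $\cM_g$ is therefore infinite.
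\end{proof}

All our degenerations have the following form.

\begin{df}
A \emph{split curve} on a smooth projective rational surface $S$ is a nodal curve
$$
C_0=R+Y,\qquad Y=\Gamma+\Phi_1+\cdots+\Phi_k \quad (k\geq 0),
$$
with the following properties:
\begin{enumerate}
\item $R$ is a smooth rational curve, $\Gamma$ is a smooth irreducible curve of positive genus, and $R\cdot\Gamma\geq 2$;
\item the $\Phi_l$ are disjoint smooth rational curves with $\Phi_l^2=-2$ and $\Phi_l\cdot R=\Phi_l\cdot\Gamma=1$;
\item $H^1(S,\OO_S(Y))=0$.
\end{enumerate}
Let $B\subset\Gamma$ be the set of nodes of $C_0$ lying on $\Gamma$. We call $C_0$ \emph{non-resonant} if $\End(J\Gamma)=\ZZ$ and no non-zero divisor supported on $B$ is principal on $\Gamma$.
\end{df}

For an effective divisor $D$ of degree $C_0\cdot R$ on $R$, we set
$$
\Lambda(D):=\bigl\{F\in H^0(S,\OO_S(C_0)):\ F|_R \mbox{ vanishes on } D\bigr\}.
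$$
By (3), the restriction map $H^0(\OO_S(C_0))\to H^0(\OO_R(C_0))$ is surjective. Since $R\cong\PP^1$, it follows that
\begin{equation}\label{dimL}
\dim\Lambda(D)=h^0(S,\OO_S(Y))+1.
\end{equation}

\begin{prop}\label{pencil}
Let $C_0=\{F_0=0\}$ be a non-resonant split curve. Let $D=\sum_{i=1}^n d_iz_i$ have degree $C_0\cdot R$, where $d_i>0$ and $z_1,\ldots,z_n\in R$ are very general. Choose $F_1\in\Lambda(D)$ with $F_1|_R\neq 0$. Then the geometric generic member $C$ of the pencil $F_0+tF_1$ is smooth, connected and disjoint from the curves $\Phi_l$, and $C\cap R=D$ as schemes. The pointed curve $[C,z_1,\ldots,z_n]$ is Jacobian general, and the pencil is not isotrivial.
\end{prop}

\begin{proof}
As $D$ is disjoint from $Y$, the section $F_1$ does not vanish on $R\cap Y$. We have $C_0\cdot\Phi_l=0$ and $F_1$ is non-zero at $R\cap\Phi_l$, so $F_1$ has no zero on $\Phi_l$. Thus $F_1$ vanishes at no node of $C_0$. Each node is then an isolated critical point of the function $t=-F_0/F_1$, and the members with small $t\neq 0$ are smooth. They are connected because $h^0(\OO_{C_0})=1$. On $R$ and on $\Phi_l$ their equation restricts to $tF_1$, which gives the assertions about intersections.

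\vskip 3pt

Consider the generalized Jacobian
$$
1\longrightarrow \mathbb T\longrightarrow G:=\Pic^0(C_0)\longrightarrow J\Gamma\longrightarrow 0.
$$
The character group of the torus $\mathbb T$ is the first homology of the dual graph of $C_0$, which is the group $\mathrm{Div}^0(B)$ of degree zero divisors supported on $B$. Up to sign, the extension is classified by the Abel--Jacobi map $\mathrm{Div}^0(B)\to J\Gamma$. A character of $\mathbb T$ extends to $G$ only if it lies in the kernel of this map, which is zero by hypothesis. Hence $G$ has no non-trivial characters.

Let $\varphi\in\End(G)$. It preserves $\mathbb T$ and acts on $J\Gamma$ as an integer $a$. Then $\varphi-a$ maps $G$ to $\mathbb T$, so it is zero. This shows that $\End(G)=\ZZ$.

\vskip 3pt

Over $\CC[[t]]$, the relative $\Pic^0$ of the pencil is a semiabelian scheme $\mathcal G$ with special fibre $G$. It is the identity component of the N\'eron model of its generic fibre, and remains so after any finite base change, see \cite[\S\S 7.4 and 9.7]{BLR}. After such a base change, the ring $\End(JC)$ acts on $\mathcal G$. The kernel of the action of the semisimple algebra $\End(JC)\otimes\QQ$ on $\mathrm{Lie}(G)$ is generated by an idempotent. An idempotent endomorphism of the free module $\mathrm{Lie}(\mathcal G)$ which vanishes on the special fibre is zero, and the action on $\mathrm{Lie}(JC)$ is faithful. Therefore $\End(JC)$ embeds in $\End(G)=\ZZ$. Since $\mathbb T\neq 1$, the Jacobian does not have potentially good reduction at $t=0$, so the pencil is not isotrivial.

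\vskip 3pt

Finally, suppose that $\sum a_iz_i\equiv 0$ on $C$, so in particular $\sum a_i=0$. The $z_i$ define sections of the pencil through smooth points of $C_0$, all lying on $R$. Thus $\OO(\sum a_iz_i)$ is a section of the separated scheme $\mathcal G$, and it must be trivial on $C_0$ as well. Choose a coordinate $u$ on $R$ such that $0$ and $\infty$ belong to $R\cap\Gamma$. Triviality on $C_0$ forces the function $\prod(u-u(z_i))^{a_i}$ to take the same value at $0$ and $\infty$, that is, $\prod u(z_i)^{a_i}=1$. Since the $z_i$ are very general, all $a_i$ vanish.
\end{proof}

To verify non-resonance we use the following observation.

\begin{lem}\label{uniform}
Let $\Gamma$ be a smooth curve of positive genus and let $M\subset\Pic(\Gamma)$ be a countable subgroup. Let $p_1+\cdots+p_d$ be a very general member of a linear system which either embeds $\Gamma$ or is a base point free $\mathfrak g^1_2$. If the class of $\sum c_ip_i$ lies in $M$, then $c_1=\cdots=c_d$.
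\end{lem}

\begin{proof}
The monodromy group of the linear system is the full symmetric group \cite[p.~111]{ACGH}, so the variety of its ordered reduced members is irreducible. There are countably many possible relations, hence a relation satisfied by a very general member holds identically. Exchanging $p_i$ and $p_j$ gives $(c_i-c_j)(p_i-p_j)\equiv 0$. But the class $p_i-p_j$ is not constant: in the first case $(p_i,p_j)$ is a general pair of points, and in the second $p_i-p_j\equiv 2p_i-\mathfrak g^1_2$. Thus $c_i=c_j$.
\end{proof}

We now describe the first family. Let $g\geq 3$. Take $S=\PP^1\times\PP^1$ if $g$ is even, and $S=\mathbb F_1$ if $g$ is odd. Let $f$ be the class of a fibre of a ruling, and let $E$ be a section with $E^2=0$ or $E^2=-1$ respectively. We choose smooth curves
$$
R\in\Bigl|E+\Bigl\lfloor\frac{g-1}{2}\Bigr\rfloor f\Bigr| \qquad\mbox{and}\qquad \Gamma\in|-K_S|.
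$$
Then $R$ is a section of the ruling, and
$$
R^2=g-2,\qquad R\cdot\Gamma=g,\qquad h^0(\OO_S(R))=g,\qquad h^0(\OO_S(\Gamma))=9,\qquad h^1(\OO_S(\Gamma))=0.
$$
The system $|R|$ embeds $S$ when $g\geq 4$, and it is the blow-down to $\PP^2$ when $g=3$. In either case it embeds the elliptic curve $\Gamma$.

\begin{prop}\label{odd}
Let $g\geq 3$ and let $\cP$ be the component of $\cP(\mu)$ which is neither hyperelliptic nor even. There is a family of non-hyperelliptic pointed curves in $\cP$ satisfying the hypotheses of Lemma \ref{special}, whose base $T$ has dimension $g+n+8$.
\end{prop}

\begin{proof}
Choose first $\Gamma$ and then $R$ very general. Then $C_0=R+\Gamma$ is a split curve with $k=0$, and $\End(J\Gamma)=\ZZ$. By Lemma \ref{uniform}, a principal divisor supported on $R\cap\Gamma$ has equal coefficients. Having degree zero, it vanishes. Hence $C_0$ is non-resonant.

Since $C_0\cdot R=2g-2$, Proposition \ref{pencil} applies to $D=\sum m_iz_i$. The resulting curve $C$ satisfies $K_S+C\equiv R$. It therefore has genus $g$, and $\omega_C\cong\OO_C(D)$. As $H^0(K_S)=H^1(K_S)=0$, restriction gives an isomorphism
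$$
H^0(S,\OO_S(R))\cong H^0(C,\omega_C).
$$
In particular the canonical map of $C$ is birational, so $C$ is not hyperelliptic.

\vskip 3pt

Suppose that all $m_i$ are even. The scheme $C\cap R=D$ is curvilinear, so it has a unique subscheme $D'$ of length $m_i/2$ at each $z_i$. This subscheme is the divisor $\sum\frac{m_i}{2}z_i$ both on $C$ and on $R$. Since $\deg D'=g-1>R^2$, a section of $\OO_S(R)$ vanishing on $D'$ vanishes on $R$. Therefore
$$
h^0(C,D')=h^0(C,\omega_C(-D'))=1,
$$
and the parity is odd. Thus $[C,z_1,\ldots,z_n]\in\cP$ in all cases.

\vskip 3pt

The pairs $(R,z)$, where $R$ is smooth and $z=(z_1,\ldots,z_n)$ consists of distinct points of $R$, form an open subset of $\PP^{g-1}\times(\PP^1)^n$, because the ruling identifies $R$ with $\PP^1$. By (\ref{dimL}), the spaces $\Lambda(\sum m_iz_i)$ form a vector bundle of rank $10$ over this set, defined over $\QQ$. Let $T$ be the open part of its projectivization where the curve is smooth, connected and non-hyperelliptic. Then $T$ is $\QQ$-rational of dimension $(g-1)+n+9$ and contains the general member of the pencil above. Being geometrically irreducible, it maps to $\cP$.
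\end{proof}

\begin{rem}
The equations are easy to write down. Let $g=2s+2$ with $s\geq 1$, let $R$ be the curve $y=x^s$, and put all of $D$ at the point $(\infty,\infty)$. One obtains the curves
$$
(y-x^s)\,G(x,y)=1,
$$
where $G$ is a general polynomial of bidegree $(2,2)$. They lie in the odd component of $\cP(2g-2)$.
\end{rem}

\section{Even components via tacnodal curves on a quadric}\label{sect2}

In this section $g\geq 4$, and we write
$$
g=6b+k+3,\qquad b\geq 0,\quad 0\leq k\leq 5.
$$
On $S_0:=\PP^1\times\PP^1$ with coordinates $(x,y)$, let $f$ and $h$ be the classes of the fibres of $x$ and $y$ respectively. The word \emph{fibre} will refer to $x$. We consider curves
$$
R\in|h+bf|\qquad\mbox{and}\qquad \Gamma\in|3h+(b+2)f|=|R-K_{S_0}|.
$$
A smooth $\Gamma$ has genus $2b+2$ and is a triple cover of the $x$-line. Total ramification at a given point imposes three conditions on $\Gamma$. Hence a general $\Gamma$ has $4b+8$ simple ramification points, which necessarily lie on distinct fibres.

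\begin{lem}\label{ram}
Let $\Gamma$ be very general, and let $N\subset\Pic(\Gamma)\otimes\QQ$ be the span of $f$ and $h$. Then every proper subset of the set of ramification points is linearly independent in $(\Pic(\Gamma)\otimes\QQ)/N$.
\end{lem}

\begin{proof}
Let $I$ be the variety of triples $(\Gamma,e,e')$, where $\Gamma$ is smooth and $e\neq e'$ are ramification points. Sections of $\OO_{S_0}(\Gamma)$ restrict surjectively to any two distinct fibres. Hence tangency to the fibres at $e$ and $e'$ imposes four independent linear conditions, and $I$ is irreducible. Thus the monodromy group acts $2$-transitively on the ramification points, and the quotient of $\QQ^{4b+8}$ by the line spanned by $(1,\ldots,1)$ is an irreducible representation.

Since $\Gamma$ is very general, the kernel of the map
$$
\QQ^{4b+8}\longrightarrow(\Pic(\Gamma)\otimes\QQ)/N
$$
given by the ramification points is invariant under monodromy. It contains $(1,\ldots,1)$, because the ramification divisor has class $K_\Gamma+2f\in N$. It remains to show that the map is not zero.

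\vskip 3pt

If it were, we would have $e-e'=\alpha f+\beta h$ in $\Pic(\Gamma)\otimes\QQ$ identically on $I$, for fixed $\alpha,\beta\in\QQ$. Exchanging $e$ and $e'$ shows that $e-e'$ is torsion identically on $I$. Now let $\Gamma$ tend along an arc to the smooth curve $v(x)y^3=u(x)$, where $u$ and $v$ are general of degree $b+2$. All ramification points of this curve are total. After a base change, two distinct ramification points $e(t)$ and $e'(t)$ therefore have the same limit. In characteristic zero, a torsion section of an abelian scheme which vanishes at one point of a connected base vanishes everywhere. Hence $e(t)\equiv e'(t)$, which is impossible in positive genus.
\end{proof}

Let $e=(e_1,\ldots,e_k)$ be points of $S_0$ on distinct fibres. Blow up each $e_l$, and then the infinitely near point given by the direction of the fibre through $e_l$. Call the resulting surface $S=S_e$. Let $\varepsilon_l$ be the sum of the total transforms of the two exceptional curves over $e_l$, and let $\Phi_l$ be the strict transform of the fibre. Then
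$$
K_S\equiv -2h-2f+\sum_{l=1}^k\varepsilon_l,\qquad \Phi_l\equiv f-\varepsilon_l,\qquad \Phi_l^2=-2.
$$

Now take $\Gamma$ very general, let $e_1,\ldots,e_k$ be $k$ of its ramification points, and then take $R$ very general. We use the same letters for the strict transforms on $S$. The curve $R$ misses the points $e_l$, while $\Gamma$ passes simply through all $2k$ centres. Setting $Y:=\Gamma+\sum\Phi_l$ and $C_0:=R+Y$, we find on $S$
\begin{equation}\label{adj}
\Gamma\equiv R-K_S,\qquad K_S+C_0\equiv 2R+\sum_{l=1}^k\Phi_l,
\end{equation}
and
\begin{equation}\label{degR}
C_0\cdot R=2b+(4b+2)+k=g-1.
\end{equation}

\begin{lem}\label{split}
The curve $C_0$ is a non-resonant split curve, and $h^0(S,\OO_S(Y))=4b+12-2k$.
\end{lem}

\begin{proof}
The fibre through $e_l$ cuts out on $\Gamma$ a divisor $2e_l+w_l$ with $w_l\neq e_l$. The two blow-ups separate $\Gamma$ and the fibre at $e_l$. Hence $\Phi_l$ meets $\Gamma$ only at $w_l$, and transversally. Since $R$ is general, $C_0$ is nodal and satisfies conditions (1) and (2).

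As $Y\cdot\Phi_l=-1$, the line bundles $\OO_S(Y)$ and $\OO_S(\Gamma)$ have the same cohomology. Because $H^1(\OO_S)=H^2(\OO_S)=0$, adjunction and Serre duality give
$$
H^1(S,\OO_S(\Gamma))\cong H^1(\Gamma,\OO_\Gamma(\Gamma))\cong H^0(\Gamma,K_S|_\Gamma)^\vee.
$$
The divisor $K_S|_\Gamma\equiv -2h-2f+2\sum e_l$ has degree $2(k-b-5)$. This is negative unless $(b,k)=(0,5)$. In that case the degree is zero, and the divisor is not principal by Lemma \ref{ram}. This proves (3). It also shows that the $2k$ centres impose independent conditions on $|3h+(b+2)f|$, whence $h^0(\OO_S(Y))=4(b+3)-2k$.

\vskip 3pt

A very general member of a very ample complete linear system on a regular surface has a Jacobian with endomorphism ring $\ZZ$, provided its genus is positive, see \cite{CG}. Thus $\End(J\Gamma)=\ZZ$. Write $R\cap\Gamma=\{p_1,\ldots,p_{4b+2}\}$ and suppose that
$$
\sum c_ip_i+\sum c'_lw_l\equiv 0 \quad\mbox{on }\Gamma.
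$$
The system $|R|$ embeds $\Gamma$ if $b\geq1$, and cuts out a base point free $\mathfrak g^1_2$ if $b=0$. By Lemma \ref{uniform}, all $c_i$ are equal, so $\sum c'_lw_l\in N$. Since $w_l\equiv f-2e_l$ and $k<4b+8$, Lemma \ref{ram} shows that all $c'_l$ vanish. Taking degrees, the $c_i$ vanish too.
\end{proof}

\begin{prop}\label{even}
Let $g\geq 4$, assume all $m_i$ are even, and let $\cP$ be the even non-hyperelliptic component of $\cP(\mu)$. There is a family of non-hyperelliptic pointed curves in $\cP$ satisfying the hypotheses of Lemma \ref{special}, whose base $T$ has dimension $g-k+n+10$.
\end{prop}

\begin{proof}
By (\ref{degR}) and Lemma \ref{split}, Proposition \ref{pencil} applies to $D=\sum\frac{m_i}{2}z_i$. The resulting curve $C$ is disjoint from the $\Phi_l$, so (\ref{adj}) gives
$$
\omega_C\cong\OO_C(2R)\cong\OO_C\Bigl(\sum m_iz_i\Bigr).
$$
Hence $C$ has genus $g$, and the associated theta characteristic is $\vartheta:=\OO_C(R)$. The curve $Y$ is reduced and connected and $H^1(\OO_S)=0$, so $H^0(\OO_S(-Y))=H^1(\OO_S(-Y))=0$. The exact sequence
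$$
0\longrightarrow\OO_S(-Y)\longrightarrow\OO_S(R)\longrightarrow\vartheta\longrightarrow0
$$
then yields
\begin{equation}\label{theta}
H^0(C,\vartheta)\cong H^0(S,\OO_S(R)),\qquad h^0(C,\vartheta)=2b+2.
\end{equation}
In particular $\vartheta$ is even.

The line bundle $\vartheta$ is special and base point free. If $C$ were hyperelliptic, $\vartheta$ would be $2b+1$ times the $\mathfrak g^1_2$. Comparing degrees would give $6b+k+2=4b+2$, that is, $g=3$. Hence $C$ is not hyperelliptic, and $[C,z_1,\ldots,z_n]\in\cP$.

\vskip 3pt

To obtain a rational parameter space, we choose the points $e_l$ first and forget $\Gamma$. The surfaces $S_e$ form a smooth projective family defined over $\QQ$. On each of them the classes $Y:=R-K_S+\sum\Phi_l$ and $C_0:=R+Y$ make sense, and $H^2(\OO_S(Y))=0$ because $(K_S-Y)\cdot f<0$. Let $U\subset S_0^k$ be the open set on which $H^1(\OO_S(Y))=0$. By Lemma \ref{split} it is non-empty, and $h^0(\OO_S(Y))=4b+12-2k$ on $U$.

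Consider the triples $(e,R,z)$, where $e\in U$, the curve $R$ is smooth and avoids the $e_l$, and $z$ consists of $n$ distinct points of $R$. They form an open subset of $S_0^k\times\PP^{2b+1}\times(\PP^1)^n$. As in (\ref{dimL}), the spaces $\Lambda(\sum\frac{m_i}{2}z_i)$ form a vector bundle of rank $4b+13-2k$ over this set, defined over $\QQ$. Let $T$ be the open part of its projectivization where the curve is smooth, connected, non-hyperelliptic and disjoint from the $\Phi_l$. It is $\QQ$-rational and contains the general member of our pencil, so it maps to $\cP$. Its dimension is
$$
2k+(2b+1)+n+(4b+12-2k)=g-k+n+10. \qedhere
$$
\end{proof}

Seen on $S_0$, the general curve of this family has class $4h+(2b+k+2)f$ and has a tacnode at each $e_l$, with both branches tangent to the fibre. Each tacnode, together with the extra fibre in the class, raises the genus by one and leaves $h^0(\vartheta)$ unchanged.

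\begin{proof}[Proof of Theorem \ref{main1}]
By the classification of \cite{KZ}, Propositions \ref{odd} and \ref{even} cover all non-hyperelliptic components, and Lemma \ref{special} gives the result for them.

The two hyperelliptic components are parametrized by the curves $y^2=P(x)$, with $P$ monic and squarefree of degree $2g+1$ or $2g+2$. The marked points are the points at infinity, which are rational and are the zeros of $dx/y$. A very general hyperelliptic Jacobian has endomorphism ring $\ZZ$, see for instance \cite{Za}. When $n=2$, the class $z_1-z_2\equiv 2z_1-\mathfrak g^1_2$ is not torsion for very general $z_1$. Hence Lemma \ref{special} applies to these families as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
Take $[C,z_1,\ldots,z_n]$ as in Theorem \ref{main1}. The line $H^0(C,\omega_C(-\sum m_iz_i))$ is defined over $\QQ$, so it has a generator $\omega$ defined over $\QQ$. By \cite{EMM}, the orbit closure of $(C,\omega)$ is an affine invariant submanifold. By \cite[Theorem 1.2]{MW}, an affine invariant submanifold containing a surface whose Jacobian has only trivial endomorphisms is a component of a stratum, or a hyperelliptic locus in such a component. If our component is hyperelliptic, the two alternatives agree. Otherwise $C$ is not hyperelliptic, and the second is excluded.
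\end{proof}

\subsection{The size of the locus of rational points.}
It remains to count the moduli of the two families.

\begin{proof}[Proof of Theorem \ref{main2}]
The hyperelliptic components are themselves unirational over $\QQ$. For the others, we show that the general fibre of $T\to\cM_{g,n}$ has dimension at most $6$.

In Proposition \ref{odd}, the surface $S$, embedded by $|R|$, is the intersection of the quadrics containing the canonical model of the trigonal curve $C$. Thus the embedding $C\subset S$ is determined up to $\Aut(S)$, which has dimension $6$. The curve $R$ is determined by the canonical divisor it cuts out. The image of $T$ therefore has dimension at least $g+n+2$.

\vskip 3pt

Consider next a very general member of the family of Proposition \ref{even}. It carries the base point free pencil $x$ of degree $4$. Since $g\geq7$, Castelnuovo's inequality shows that $C$ is not trigonal. It is not hyperelliptic or a plane quintic, and it is not bielliptic because $\End(JC)=\ZZ$. By Mumford's refinement of Martens' theorem \cite[p.~193]{ACGH}, it has finitely many pencils of degree $4$.

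The union of $Y$ with $b$ general fibres is reduced and connected, and has class $C-h$. The argument for (\ref{theta}) thus gives $h^0(C,\OO_C(h))=2$, and after shrinking $T$ this holds for all members. So $y$ is the map given by the complete linear system $|\vartheta(-bf)|$. The pointed curve therefore determines $(x,y)\colon C\to S_0$ up to $\Aut(S_0)$ and finitely many choices. The $e_l$ are the singular points of the image, and $R$ is determined by $D$ through (\ref{theta}). Hence the image of $T$ has dimension at least $g-k+n+4\geq g+n-1$.
\end{proof}

All the curves constructed here have gonality at most $4$, and our method says nothing about the following question.

\begin{prob}
Which components of strata contain a point defined over $\QQ$, with rational zeros, whose underlying curve is Brill--Noether general?
\end{prob}

\section{Quadratic differentials via hyperelliptic curves}\label{sect3}

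The divisor of a holomorphic abelian differential on a hyperelliptic curve is invariant under the involution. This constraint disappears for differentials of higher order or with poles, and we exploit this by means of the approximate square roots of \cite{Me} and \cite{Sh}.

\begin{prop}\label{mestre}
Let $g\geq 2$ and $\kappa\geq1$. Let $m_1,\ldots,m_n$ be non-zero integers such that
$$
\sum m_i=\kappa(2g-2)\qquad\mbox{and}\qquad 2g+4\leq\sum|m_i|\leq 4g+4.
$$
Then there is a hyperelliptic curve of genus $g$ over $\QQ$ with a $\kappa$-differential whose divisor is $\sum m_iz_i$. The $z_i$ are rational, are not Weierstrass points, and have distinct images in $\PP^1$.
\end{prop}

\begin{proof}
Write $\sum|m_i|=2d$, so that $g+2\leq d\leq 2g+2$. Choose distinct $a_1,\ldots,a_n\in\QQ$ and set
$$
P:=\prod_{i=1}^n(x-a_i)^{|m_i|},\qquad Q:=\prod_{m_i<0}(x-a_i)^{|m_i|}.
$$
Then $d-\deg Q=\kappa(g-1)$. Let $A_0\in\QQ[x]$ be the monic polynomial of degree $d$ with $\deg(A_0^2-P)<d$. Put $A:=A_0+\eta$, where $\eta\in\QQ[x]$ is general of degree $2g+2-d<d$. The polynomial
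$$
\Delta:=A^2-P=(A_0^2-P)+2A_0\eta+\eta^2
$$
has degree $2g+2$.

We claim that $\Delta$ is squarefree. The curve $X:=\{w^2=P(x),\ w\neq0\}$ is \'etale over the $x$-line. For all but finitely many values of the constant term of $\eta$, we have $A(a_i)\neq0$ for all $i$, and the function $A-w$ has only simple zeros on $X$. A root $x_0$ of $\Delta$ then differs from all $a_i$, so $(x_0,A(x_0))\in X$. At this point $A+w\neq0$, and $\Delta=(A-w)(A+w)$ vanishes simply.

\vskip 3pt

Hence $C\colon y^2=\Delta(x)$ has genus $g$, and $(A-y)(A+y)=P$ on $C$. Set $z_i^{\pm}:=(a_i,\pm A(a_i))$. The function $A-y$ vanishes to order $|m_i|$ at $z_i^+$ and has no other zeros. Since $d>g+1$, it has a pole of order $d$ at each of the two points at infinity, where $dx/y$ vanishes to order $g-1$. Therefore the $\kappa$-differential
$$
q:=\frac{A-y}{Q}\Bigl(\frac{dx}{y}\Bigr)^{\kappa}
$$
has divisor $\sum_{m_i>0}m_iz_i^++\sum_{m_i<0}m_iz_i^-$.
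\end{proof}

For $\kappa=1$, this gives a rational point on every stratum of meromorphic differentials of genus $g\geq2$ whose polar divisor has degree between $3$ and $g+3$, though not necessarily on each of its components.

\begin{proof}[Proof of Theorem \ref{main3}]
By Lanneau's classification \cite{La}, for $g\geq5$ every stratum of holomorphic quadratic differentials has exactly one non-hyperelliptic component. The hyperelliptic components consist of the differentials
$$
x^j\,\frac{dx^2}{y^2}\quad\mbox{on}\quad y^2=\Delta(x),\qquad j \mbox{ odd},\quad 1\leq j\leq 2g-3.
$$
The component is determined by $j$, by whether $\Delta(0)=0$, and by whether $\deg\Delta$ equals $2g+1$ or $2g+2$. Taking $\Delta\in\QQ[x]$ monic and squarefree with $\Delta(0)\in\{0,1\}$ makes all zeros rational, and gives infinitely many points on each of these components.

\vskip 3pt

For the remaining component, apply Proposition \ref{mestre} with $\kappa=2$ and $\sum|m_i|=4g-4$. The divisor of $q$ is not invariant under the hyperelliptic involution. Hence $q$ is not the square of an abelian differential, and it does not lie in a hyperelliptic component.

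Here $\eta$ has degree $4$, so the data $(a_1,\ldots,a_n,\eta)$ range over a dense open subset of an affine space of dimension $n+5$. The pointed curve determines $x$ up to $\mathrm{PGL}_2$. Given $x$, it determines the $a_i$ and hence $P$. It then determines $A-y$ up to sign, through its divisor and its norm $P$, and thus determines $A$ by taking the trace. The fibres of the map to the stratum therefore have dimension at most $3$. Its image has positive dimension, and the rational parameter values give infinitely many points.
\end{proof}

\end{document}
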